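\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{\bfseries Hard wall partition functions and hole probabilities for the two-dimensional Coulomb gas at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A hard wall placed inside the droplet of a two-dimensional Coulomb gas collects a positive fraction of the $N$ particles in a layer of width $1/N$. Away from the solvable coupling $\beta=2$, the logarithm of the resulting partition function has been known only at its leading order $N^2$. We determine the terms of order $N\log N$ and $N$ for every $\beta>0$, for real-analytic walls of arbitrary shape and with no symmetry of the potential. The wall contributes one new constant, depending only on $\beta$, and the entropy of its surface charge. A conformal change of variables takes a neighbourhood of the wall to a cylinder on which the surface charge is uniform, and the entropy arises from the Jacobian, regarded as a linear statistic. The wall layer is separated from the bulk by an energy inequality averaged over random grids. As a consequence, hole probabilities are obtained up to a factor $e^{o(N)}$ at all temperatures. At $\beta=4$ the $N\log N$ term vanishes, and the term of order $N$ depends on the hole only through the charge it displaces.
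\end{abstract}

\section{Introduction}
\subsection{The Coulomb gas and its partition function --- soft walls}

Consider $N$ unit charges in a closed set $\Sigma\subset\C$. They repel through the pair potential $g(z)=-\log|z|$ and are subject to a one-body potential $NQ/2$. At inverse temperature $\beta>0$ the partition function is
\begin{equation}\label{Z}
Z_{N,\beta}(Q;\Sigma)=\frac1{N!}\int_{\Sigma^N}\prod_{j<k}|z_j-z_k|^\beta\prod_{j=1}^Ne^{-\beta NQ(z_j)/2}\,d^2z_j .
\end{equation}
This is the one-component plasma. For $\beta=2$ it describes the eigenvalues of random normal matrices. At leading order the charges follow the equilibrium measure $\mu$, which minimises
\[
I_Q[\mu]=\iint g(z-w)\,d\mu(z)\,d\mu(w)+\int Q\,d\mu
\]
among probability measures on $\Sigma$. Suppose that $\mu$ has a regular, bounded density $\rho$ on a compact set $S$, called the droplet. Lebl\'e and Serfaty \cite{LS} proved that, for every $\beta>0$,
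\begin{equation}\label{LS}
\log Z_{N,\beta}=-\frac\beta2N^2I_Q[\mu]-\Big(1-\frac\beta4\Big)N\log N+\bigg(f_2(\beta)-\Big(1-\frac\beta4\Big)\int_S\rho\log\rho\,d^2z\bigg)N+o(N),
\end{equation}
with $f_2(\beta)$ independent of $Q$. Quantitative versions are given in \cite{BBNY,AS}.

\subsection{Hard walls inside the droplet --- hole probabilities}

Now exclude the charges from an open part $U$ of the droplet. The ratio
\[
\mathcal P_N(U)=\frac{Z_{N,\beta}(Q;\C\setminus U)}{Z_{N,\beta}(Q;\C)}
\]
is the probability that the unconstrained gas leaves $U$ empty. The displaced charge is swept onto $\partial U$, so the equilibrium measure has a singular part. Its entropy with respect to area is infinite, and \eqref{LS} does not apply.

The leading behaviour $\log\mathcal P_N(U)\sim-cN^2$ is well understood. It was obtained by Adhikari and Reddy \cite{AR} for the Ginibre ensemble, by Adhikari \cite{Ad} for general $\beta$ and radial potentials, and by Charlier \cite{Ch23} for general $\beta$ and $Q$. The constrained minimisation problem was studied in \cite{ASZ}.

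The existing expansions beyond this order use the determinantal structure at $\beta=2$. For circular walls and radial potentials they go back to Forrester \cite{Fo92}, and have been carried to the constant term in \cite{Ch24,AFLS,SF}. For a gas in a Jordan domain with $Q=0$ there is the work of Johansson and Viklund \cite{JV}. Also at $\beta=2$, Cronvall and Wennman \cite{CW} proved universality of the local statistics at an analytic wall. At general $\beta$, precise results are available when the charges are constrained to lie \emph{on} a curve \cite{CJ}. The layer next to a wall is a different system, since its particles also move transversally; it is known in the physics literature as the counter-ion gas at a charged line \cite{ST}. For $\beta\ne2$ and a wall inside the droplet, we know of no earlier result that identifies any term of $\log Z_{N,\beta}$ after the first. Our aim is to find the next two.

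\subsection{Hard walls inside the droplet --- arbitrary coupling}

Our starting point is an observation of Shen and Forrester \cite{SF}. They pass between a cylinder and an annulus by the exponential map, and note that the two partition functions differ by a Jacobian, which is the exponential of a linear statistic. We apply this to a neighbourhood of an arbitrary analytic wall. The cylinder coordinate is now the analytic continuation of the cumulative surface charge. In this coordinate every wall layer is the same homogeneous system, and the Jacobian carries all the dependence on shape.

Let $Q$ be continuous on $\Sigma$. We assume that there are a probability measure $\mu$ on $\Sigma$ and a constant $c$ such that
\begin{equation}\label{zeta}
\zeta(z):=\int g(z-w)\,d\mu(w)+\tfrac12\big(Q(z)-c\big)
\end{equation}
is nonnegative on $\Sigma$ and vanishes on the support of $\mu$. These are the usual conditions characterising the equilibrium measure. We further assume the following.
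\begin{itemize}
\item[(H1)] $d\mu=\rho\,1_S\,d^2z+\sigma\,1_\Gamma\,|dz|$. Here $S$ is compact, $\partial S$ is a finite union of $C^1$ arcs, and $\rho$ is positive and Lipschitz on $S$. The wall $\Gamma$ is a finite union of disjoint real-analytic Jordan curves, and $\sigma$ is positive and real-analytic on $\Gamma$. Either $S$ or $\Gamma$ may be empty.
\item[(H2)] Near each curve of $\Gamma$, the set $\Sigma$ consists of the curve and one of its two sides, and $\zeta$ vanishes there.
\item[(H3)] $e^{-N_0\zeta}$ is integrable over $\Sigma$ for some $N_0$.
\end{itemize}
Write $m=\int_\Gamma\sigma\,|dz|$ for the fraction of the charge that lies on the wall.

\begin{thm}\label{T1}
There are finite convex functions $f_1,f_2$ on $(0,\infty)$, defined in \eqref{fd} below, with the following property. For every $\beta>0$ and every pair $(Q,\Sigma)$ satisfying {\rm(H1)--(H3)}, as $N\to\infty$,
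\begin{equation}\label{main}
\log Z_{N,\beta}(Q;\Sigma)=-\frac\beta2N^2I_Q[\mu]-\Big(1-\frac\beta4\Big)(1+m)N\log N+\Phi(\beta)N+o(N),
\end{equation}
where
\begin{equation}\label{Phi}
\Phi(\beta)=(1-m)f_2(\beta)+mf_1(\beta)-\Big(1-\frac\beta4\Big)\bigg(\int_S\rho\log\rho\,d^2z+2\int_\Gamma\sigma\log\sigma\,|dz|\bigg).
\end{equation}
Moreover, $f_1(2)=1-\log2$ and $f_2(2)=\frac12\log(2\pi^2)$.
\end{thm}

\begin{remark}
The spacing between particles is $(N\rho)^{-1/2}$ in the bulk and $(N\sigma)^{-1}$ at the wall. In \eqref{main}, each particle contributes $2-\beta/2$ times the logarithm of its spacing, plus a constant. This is why wall particles count twice in both the $N\log N$ term and the entropy. When $\Gamma$ is empty we recover \eqref{LS}, which is not used in the proof.
\end{remark}

To state the consequence for holes, suppose that $Q$ is continuous on $\C$ with $\liminf_{z\to\infty}Q(z)/\log|z|>2$. Suppose that its equilibrium measure on $\C$ satisfies (H1) with $\Gamma=\emptyset$, with droplet $S_0$ and density $\rho=\Delta Q/4\pi$. Let $U$ be a finite union of real-analytic Jordan domains whose closures are disjoint and lie in the interior of $S_0$. Assume that $Q$ is real-analytic near $\partial U$. Let $Q^U$ be the harmonic function in $U$ that equals $Q$ on $\partial U$, and let $\partial_n$ be the outward normal derivative. Set
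\begin{equation}\label{sigma}
\sigma=\frac1{4\pi}\,\partial_n(Q-Q^U),\qquad m=\int_U\rho\,d^2z .
\end{equation}

\begin{cor}\label{C1}
In this setting, for every $\beta>0$,
\begin{multline*}
\log\mathcal P_N(U)=-\frac{\beta N^2}{16\pi}\int_U|\nabla(Q-Q^U)|^2\,d^2z-\Big(1-\frac\beta4\Big)mN\log N\\
+\bigg(m\big(f_1(\beta)-f_2(\beta)\big)-\Big(1-\frac\beta4\Big)\Big(2\int_{\partial U}\sigma\log\sigma\,|dz|-\int_U\rho\log\rho\,d^2z\Big)\bigg)N+o(N).
\end{multline*}
\end{cor}

Two further special cases are as follows. The first is the lower tail of the spectral radius in the $\beta$-Ginibre ensemble. The second expresses $f_1$ as a limit of Vandermonde integrals.

\begin{prop}\label{P1}
Let $\beta>0$.

{\rm(i)} For $Q=|z|^2$, $\Sigma=\C$ and $0<t<1$,
\begin{multline*}
\log\Pr\big(\max_j|z_j|\le t\big)=-\frac\beta2\Big(t^2-\frac{t^4}4-\log t-\frac34\Big)N^2-\Big(1-\frac\beta4\Big)(1-t^2)N\log N\\
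+(1-t^2)\bigg(f_1(\beta)-f_2(\beta)-\Big(1-\frac\beta4\Big)\log\frac{(1-t^2)^2}{4\pi t^2}\bigg)N+o(N).
\end{multline*}

{\rm(ii)} For a real-analytic Jordan domain $\Omega$ of logarithmic capacity $\kappa$,
\[
\log Z_{N,\beta}(0;\overline\Omega)=\frac\beta2N^2\log\kappa-\Big(2-\frac\beta2\Big)N\log\frac N{2\pi\kappa}+f_1(\beta)N+o(N).
\]
\end{prop}

\begin{proof}[Proof of Corollary \ref{C1} and Proposition \ref{P1}]
See \S\ref{S5.1}.
\end{proof}

\begin{remark}
We evaluate $f_1$ and $f_2$ in closed form only at $\beta=2$. At that coupling the expansion continues with a term of order $\sqrt N$ for circular walls \cite{Ch24,SF}. Our method does not reach this order.
\end{remark}

\subsection{Organisation of the paper}

Section \ref{S2} sets up the map to the cylinder and defines two model problems on a square. The lower bound in \eqref{main} is proved in Section \ref{S3} by assembling copies of these. The upper bound, which is the main step, is proved in Section \ref{S4}. Section \ref{S5} treats the special cases and compares with the exact results at $\beta=2$. Appendix \ref{App} contains two averaging estimates for vector fields.

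Several of the tools are established ones. The splitting of the energy is that of Sandier and Serfaty \cite{SS}. The smearing of charges goes back to Onsager, and is used here as in \cite{RS}. Subadditivity of Neumann energies is used as in \cite{AS}. Localising a Coulomb energy by averaging over moving cells is an idea of Conlon, Lieb and Yau \cite{CLY} and of Graf and Schenker \cite{GS}. We average over the size of the cells as well. This lets us use the same cell problems for both bounds, on the two scales $N^{-1/2}$ and $N^{-1}$ at once, with no screening construction.

\section{Coulomb gas at a wall --- mapping to the cylinder and cell problems}\label{S2}

\subsection{The energy of a neutral system}

By a \emph{background} we mean a compactly supported positive measure $\tau$ that is the sum of a bounded area density and a bounded density on smooth curves. For distinct points $\mathbf z=(z_1,\dots,z_n)$ and a background of mass $n$, put
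\[
F(\mathbf z;\tau)=\frac12\iint_{x\ne y}g(x-y)\,d\Big(\sum_j\delta_{z_j}-\tau\Big)(x)\,d\Big(\sum_j\delta_{z_j}-\tau\Big)(y).
\]
Substituting \eqref{zeta} in \eqref{Z} gives $Z_{N,\beta}=e^{-\beta N^2I_Q[\mu]/2}\,Y_N$, where
\begin{equation}\label{Y}
Y_N=\frac1{N!}\int_{\Sigma^N}\exp\Big(-\beta F(\mathbf z;N\mu)-\beta N\sum_j\zeta(z_j)\Big)\prod_jd^2z_j .
\end{equation}
Thus \eqref{main} asserts that
\begin{equation}\label{Lambda}
\Lambda_N:=\frac1N\log Y_N+\Big(1-\frac\beta4\Big)(1+m)\log N\longrightarrow\Phi(\beta).
\end{equation}

Let $D$ be either $\C$ or a bounded Lipschitz domain. For a signed measure $\nu$ on $\overline D$ of total mass zero, define
\[
\|\nu\|_D^2=2\pi\sup\Big\{\Big(\int\psi\,d\nu\Big)^2:\ \psi\text{ smooth},\ \int_D|\nabla\psi|^2\le1\Big\}.
\]
This equals $\iint G_D\,d\nu\,d\nu$, where $G_D$ is the Neumann function of $D$. We take the version of $G_D$ with constant boundary flux, so that $G_D(x,y)-g(x-y)$ is harmonic in each variable. For $D=\C$ we omit the subscript, and then $\|\nu\|^2=\frac1{2\pi}\int|\nabla g*\nu|^2$.

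Let $\delta_z^t$ be the uniform probability measure on the disc of centre $z$ and radius $t$. Its self-energy is $\frac14-\log t$. The function $k_t=g-g*\delta_0^t$ satisfies $0\le k_t(x)\le\log^+(t/|x|)$. Given radii $t_j$ for which the discs about the $z_j$ lie in $D$, set $\nu=\sum_j\delta_{z_j}^{t_j}-\tau$ and define
\begin{equation}\label{smear}
2F_D(\mathbf z;\tau)=\|\nu\|_D^2+\sum_j\Big(\log t_j-\frac14\Big)+P-2\sum_j\int k_{t_j}(z_j-x)\,d\tau(x),
\end{equation}
where
\[
P=\sum_{i\ne j}\Big(g(z_i-z_j)-\iint g(x-y)\,d\delta_{z_i}^{t_i}(x)\,d\delta_{z_j}^{t_j}(y)\Big).
\]
Each term of $P$ is nonnegative, because $g$ is superharmonic. Expanding the square shows that $F_\C=F$. By the mean value property of $G_D-g$, the right side of \eqref{smear} does not depend on the radii.

We need two properties of $F_D$. First, let $D_i\subset D$ be disjoint, and let each carry a neutral system $(\mathbf z_i,\tau_i)$. The Cauchy--Schwarz inequality gives $\|\sum\nu_i\|_D^2\le\sum\|\nu_i\|_{D_i}^2$. Letting the radii tend to zero, we obtain
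\begin{equation}\label{sub}
F_D\Big(\bigcup_i\mathbf z_i;\sum_i\tau_i\Big)\le\sum_iF_{D_i}(\mathbf z_i;\tau_i).
\end{equation}
Second, let $\varphi$ be conformal on a neighbourhood of $\overline D$. The norm $\|\cdot\|_D$ is conformally invariant, while $g(\varphi(x)-\varphi(y))-g(x-y)\to-\log|\varphi'(x)|$ as $y\to x$. Hence
\begin{equation}\label{conf}
F_{\varphi(D)}(\varphi(\mathbf x);\varphi_*\tau)=F_D(\mathbf x;\tau)+\frac12\sum_j\log|\varphi'(x_j)|.
\end{equation}

\subsection{The two model problems}

Let $\square=(0,1)\times(-\frac12,\frac12)$. The index $d\in\{1,2\}$ will denote the dimension of the background.
\begin{itemize}
\item For $d=2$, let $\omega_2$ be area measure on $\square$, and let the particles occupy $\square_2=\square$.
\item For $d=1$, let $\omega_1$ be length measure on the horizontal midline of $\square$, and let the particles occupy the upper half $\square_1$.
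\end{itemize}
With $n$ particles the spacing is $n^{-1/d}$. In these units the partition function is
\[
K_{d,n}(\beta)=\frac1{n!}\int_{\square_d^n}\exp\Big(-\beta\Big(F_\square(\mathbf x;n\omega_d)+\frac n{2d}\log n\Big)\Big)\prod_{j=1}^nn^{2/d}\,d^2x_j,\qquad K_{d,0}=1.
\]
We define
\begin{equation}\label{fd}
f_d(\beta)=\limsup_{n\to\infty}\frac1n\log K_{d,n}(\beta).
\end{equation}

\begin{lemma}\label{finite}
The functions $f_1,f_2$ are finite and convex, hence continuous, on $(0,\infty)$.
\end{lemma}

\begin{proof}
Each $\log K_{d,n}$ is convex in $\beta$, so it is enough to prove finiteness.

For $n=k^d$, cover the support of $\omega_d$ by $n$ squares of side $1/k$, centred on the midline if $d=1$. Put one particle in each. By \eqref{sub} and \eqref{conf}, $K_{d,n}\ge K_{d,1}^n$. Thus $f_d>-\infty$.

For the upper bound, \eqref{sub} gives $F_\square\ge F$. Using \eqref{smear} in the plane with all radii equal to $n^{-1/d}$, we get
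\[
F_\square+\frac n{2d}\log n\ge\tfrac12\|\nu\|^2-Cn .
\]
For $d=2$ this gives $K_{2,n}\le e^{Cn}n^n/n!$.

For $d=1$, test $\nu$ against $\log(1+n|y|)$, multiplied by a fixed cutoff that equals $1$ on all the discs. This function vanishes on the background and has Dirichlet integral $O(n)$. Smearing changes its value at a particle by at most $1$. Therefore $\sum_j\log(1+ny_j)\le n+C\sqrt n\,\|\nu\|$, where $y_j$ is the height of $x_j$. It follows that
\[
\beta\Big(F_\square+\frac n2\log n\Big)\ge2\sum_j\log(1+ny_j)-C_\beta n .
\]
Since $\int_{\square_1}n^2(1+ny)^{-2}\,d^2x\le n$, we get $K_{1,n}\le e^{C_\beta n}n^n/n!$.
\end{proof}

\subsection{Mapping a wall to the cylinder}

Let $\Gamma_i$ be a component of $\Gamma$, with charge $m_i$. Orient it so that $\Sigma$ lies to its left. The cumulative charge
\[
w(z)=\int^z\sigma\,|dz|
\]
is a real-analytic diffeomorphism of $\Gamma_i$ onto $\mathbb R/m_i\mathbb Z$. It therefore extends to a conformal map from a neighbourhood of $\Gamma_i$ into the cylinder $\C/m_i\mathbb Z$. Under this map the wall becomes the axis $\operatorname{Im}w=0$, the gas lies above it, and $\sigma|dz|$ becomes length measure. On the wall, $|w'|=\sigma$. For a uniformly charged circle, $w$ is a multiple of $i\log z$, which is the change of variables of \cite{SF}.

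We use two kinds of cell. Each has a dimension $d$, a side $\ell$, a centre $z_A$, a density $\varrho_A$ and a nominal occupation number $\bar n_A$.
\begin{itemize}
\item A \emph{bulk cell} ($d=2$) is a square $A\subset S$ of side $\ell$. We set $\varrho_A=\rho(z_A)$ and $\bar n_A=N\varrho_A\ell^2$.
\item A \emph{wall cell} ($d=1$) is the preimage $A$ under $w$ of a square of side $\ell$ whose midline lies on the axis. We set $\varrho_A=\sigma(z_A)$ and $\bar n_A=N\ell$.
\end{itemize}
In both cases $A=\varphi(\square)$ with $\varphi$ conformal and $A\cap\Sigma=\varphi(\square_d)$ up to a null set. Put $\omega_A=\varphi_*\omega_d$. By \eqref{conf},
\[
e^{-\beta F_A(\mathbf z;n\omega_A)}\prod_jd^2z_j=e^{-\beta F_\square(\mathbf x;n\omega_d)}\exp\Big(\Big(2-\frac\beta2\Big)\sum_j\log|\varphi'(x_j)|\Big)\prod_jd^2x_j .
\]
Thus the cell differs from the model problem only by a linear statistic. For a bulk cell $|\varphi'|=\ell$. For a wall cell $|\varphi'|=(\ell/\varrho_A)(1+O(\ell))$. Integrating, we obtain
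\begin{equation}\label{cell}
\log\frac1{n!}\int_{(A\cap\Sigma)^n}e^{-\beta F_A(\mathbf z;n\omega_A)}\prod_jd^2z_j=\log K_{d,n}(\beta)+\frac{\beta-4}{2d}\,n\log\frac{N\varrho_An}{\bar n_A}+O(n\ell).
\end{equation}

In what follows $\lambda=N^{-1/4}$, and $\dist(z)$ is the distance from $z$ to $\Gamma$. It is $+\infty$ if $\Gamma$ is empty.

\section{The lower bound and the assembly of cells}\label{S3}

\begin{prop}\label{lower}
We have $\liminf_{N\to\infty}\Lambda_N\ge\Phi(\beta)$.
\end{prop}

\begin{proof}
Fix integers $n_1,n_2\ge1$. Constants in this proof may depend on them.

Cover each $\Gamma_i$ by $\lfloor Nm_i/n_1\rfloor$ wall cells of equal side. Next, tile the plane by boxes of side $\lambda$, and keep those that lie in $S$ at distance at least $\lambda$ from $\Gamma$. Pack each such box $B$ with a maximal square array of bulk cells of area $n_2/(N\min_B\rho)$. For large $N$ all the cells are disjoint. Put $n_A=n_d$ particles in each cell $A$ of dimension $d$. Note that $\bar n_A=n_A(1+O(\lambda))$.

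The measure $R=N\mu-\sum_An_A\omega_A$ is nonnegative. By (H1), its mass is an integer $k=O(N^{3/4})$. Its part on each $\Gamma_i$ is a bounded multiple of $\sigma|dz|$. Let $R'$ be obtained from $R$ by spreading this singular part uniformly over a fixed disc in $\Sigma$ on which $\zeta=0$; such a disc exists by (H2). Then $R'$ has mass $k$ and density $O(N)$. The potential of $R'-R$ is Lipschitz uniformly in $N$, and $\|R'-R\|=O(1)$.

Denote the particles in the cells by $\mathbf z$. Let the remaining $k$ particles $\mathbf y$ be independent with law $R'/k$. (If $k=0$ this step is omitted.) Averaging over $\mathbf y$ gives
\begin{multline*}
\E\,F(\mathbf z\cup\mathbf y;N\mu)=F\Big(\mathbf z;\sum_An_A\omega_A\Big)+\int g*(R'-R)\,d\Big(\sum_j\delta_{z_j}-\sum_An_A\omega_A\Big)\\
+\frac12\|R'-R\|^2-\frac1{2k}\iint g(x-y)\,dR'(x)\,dR'(y).
\end{multline*}
Each cell is neutral and has diameter $O(N^{-1/2})$, so the second term is $O(\sqrt N)$. The last term is at most $Ck$, since $g$ is bounded below on bounded sets. By \eqref{sub},
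\[
\E\,F(\mathbf z\cup\mathbf y;N\mu)\le\sum_AF_A+O(N^{3/4}),
\]
where $F_A$ is the energy of the particles of $\mathbf z$ in $A$ with background $n_A\omega_A$.

In \eqref{Y}, distribute the first $N-k$ labels among the cells. There are $(N-k)!/\prod_An_A!$ ways to do so. Apply Jensen's inequality to the integral over the last $k$ variables. The law $R'/k$ has density $O(N)$, and $\zeta$ vanishes at all the points used. We obtain
\[
Y_N\ge e^{-O(N^{3/4}\log N)}\prod_A\frac1{n_A!}\int_{(A\cap\Sigma)^{n_A}}e^{-\beta F_A}\prod_jd^2z_j .
\]
The wall cells contain $Nm-O(1)$ particles and the bulk cells contain $N(1-m)-O(N^{3/4})$. Inserting \eqref{cell} and passing to the limit in the Riemann sums gives
\[
\liminf_{N\to\infty}\Lambda_N\ge\frac{1-m}{n_2}\log K_{2,n_2}+\frac m{n_1}\log K_{1,n_1}-\Big(1-\frac\beta4\Big)\Big(\int_S\rho\log\rho+2\int_\Gamma\sigma\log\sigma\Big).
\]
Now let $n_1$ and $n_2$ tend to infinity along sequences attaining the upper limits in \eqref{fd}.
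\end{proof}

\section{The upper bound and averaging over grids}\label{S4}

\begin{prop}\label{upper}
We have $\limsup_{N\to\infty}\Lambda_N\le\Phi(\beta)$.
\end{prop}

The proof occupies this section. It uses a small parameter $\eta>0$, and the derived quantities
\[
T=\eta^{-1/2},\qquad\theta=\eta^{1/5},\qquad L=\tfrac14+\log(1/\eta).
\]
A second parameter $b_0$ is taken large in terms of $\eta$, and then $N$ is taken large in terms of both. Constants $C$, and those implied by $\lesssim$, depend only on $\beta$, $Q$ and $\Sigma$.

\subsection{The excess energy and the random grid}

Assign to each point $z$ the length scale
\[
r(z)=N^{-1}\quad\text{if }\dist(z)\le\lambda,\qquad r(z)=N^{-1/2}\quad\text{if }\dist(z)>\lambda .
\]
Fix distinct points $z_1,\dots,z_N\in\Sigma$. Write $r_j=r(z_j)$, and let $N_w$ be the number of points with $\dist(z_j)\le\lambda$. Smear each $z_j$ over the disc of radius $\eta r_j$, and set
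\[
\nu=\sum_j\delta_{z_j}^{\eta r_j}-N\mu,\qquad E=\nabla g*\nu,\qquad\cE=N+\|\nu\|^2+P,\qquad H=F(\mathbf z;N\mu)-\frac12\sum_j\log r_j .
\]
Here $P$ is as in \eqref{smear}. With these radii, each integral in the last term of \eqref{smear} is $O(\eta)$. Hence
\begin{equation}\label{H}
2H\ge\|\nu\|^2+P-LN-C\eta N\ge\cE-CLN .
\end{equation}
Since $\dv E=-2\pi\nu$, any Lipschitz function $\psi$ that is constant outside a compact set satisfies
\begin{equation}\label{test}
\Big|\int\psi\,d\nu\Big|\le\frac1{2\pi}\|\nabla\psi\|_{L^2}\,\|E\|_{L^2(\operatorname{supp}\nabla\psi)} .
\end{equation}

We now choose a random family of disjoint cells. The symbol $\E$ denotes the average over this choice, with the $z_j$ fixed. Let $b$ have density $1/(Tb)$ on $[b_0,e^Tb_0]$.
\begin{itemize}
\item Take a square grid of mesh $bN^{-1/2}$, with uniformly random orientation and position. The bulk cells are those squares whose concentric doubles lie in $S\cap\{\dist>2\lambda\}$.
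\item On the cylinder of each $\Gamma_i$, take $\lfloor Nm_i/b\rfloor$ consecutive wall cells of side $b/N$, starting from a uniformly random point of the axis.
\end{itemize}
On a cell of dimension $d$ we have $r=N^{-1/d}$, $\ell=br$ and $\bar n_A\asymp b^d$. Also $\sum_A\bar n_A=N+o(N)$, uniformly over the grids.

A particle \emph{belongs} to the cell $A$ if its disc is contained in $A$. Let $\mathbf z_A$ be the set of such particles and $n_A$ their number, and put
\[
H_A=F_A(\mathbf z_A;n_A\omega_A)-\frac{n_A}2\log r .
\]
A particle that belongs to no cell is called \emph{stray}. A stray particle whose disc meets the boundary of a cell is called \emph{marginal}.

\subsection{Counting estimates}

Let $\chi(z)=1+\log(1+N\dist(z))$ if $\dist(z)\le\lambda$, and $\chi(z)=1$ otherwise. Define
\[
\Pi=\sum_A\frac{(n_A-\bar n_A)^2}{\bar n_A}+\sum_{j\ \rm stray}\chi(z_j)+|N_w-Nm|\log N .
\]

\begin{lemma}\label{count}
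For every grid, $\Pi\lesssim b_0^{-1/5}\cE$.
\end{lemma}

\begin{proof}
For the last term, apply \eqref{test} to functions of $\dist(z)$ that decrease from $1$ to $0$ across $[\lambda/4,\lambda/2]$ and across $[2\lambda,3\lambda]$. Their integrals against the smeared particles bound $N_w$ from below and above. Their Dirichlet integrals are $O(1/\lambda)$, and their integrals against $\mu$ are $m+O(\lambda)$. Since $\cE\ge N$,
\begin{equation}\label{Nw}
|N_w-Nm|\lesssim N\lambda+(\cE/\lambda)^{1/2}\lesssim N^{-1/4}\cE .
\end{equation}

For the first term, work in the coordinate in which $A$ is a square. Choose functions $0\le\psi^-\le\psi^+\le1$ as follows. The function $\psi^+$ equals $1$ on $A$. The function $\psi^-$ vanishes outside $A$ and within a distance $Cr$ of $\partial A$. Both pass between $0$ and $1$ in a layer of width comparable to $\sqrt b\,r$ along $\partial A$. Then $n_A$ lies between the integrals of $\psi^-$ and $\psi^+$ against the smeared particles. Moreover,
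\[
\int|\nabla\psi^\pm|^2\lesssim\sqrt b,\qquad N\int\psi^\pm\,d\mu=\bar n_A\big(1+O(b^{-1/2})\big).
\]
Write $2A$ for the doubled cell. By \eqref{test}, $(n_A-\bar n_A)^2\lesssim\bar n_A^2/b+\sqrt b\int_{2A}|E|^2$. The doubled cells have bounded overlap and $\bar n_A\gtrsim b$, so
\begin{equation}\label{disc}
\sum_A\frac{(n_A-\bar n_A)^2}{\bar n_A}\lesssim b_0^{-1/2}\cE .
\end{equation}
By the Cauchy--Schwarz inequality, the number $s$ of stray particles satisfies
\begin{equation}\label{s}
s=N-\sum_An_A\le o(N)+\sum_A|n_A-\bar n_A|\lesssim b_0^{-1/4}\cE .
\end{equation}

It remains to control the logarithm in $\chi$, and for this we may assume $\Gamma\neq\emptyset$. Let
\[
\Theta(z)=\log\big(1+N\min(\dist(z),\lambda)/b_0\big),
\]
and let $\Theta_*\le\log N$ be its maximum. Then $\int|\nabla\Theta|^2\lesssim N/b_0$, and smearing changes $\Theta(z_j)$ by $O(1/b_0)$. Since $\Theta$ vanishes on $\Gamma$, we have $\int\Theta\,d\mu\le(1-m)\Theta_*$. The $N-N_w$ particles with $\dist>\lambda$ each have $\Theta=\Theta_*$. So \eqref{test} and \eqref{Nw} give
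\[
\sum_{\dist(z_j)\le\lambda}\Theta(z_j)\le\Theta_*(N_w-Nm)+Cb_0^{-1/2}\cE\lesssim b_0^{-1/2}\cE .
\]
Where $\dist\le\lambda$ we have $\chi\le1+\log b_0+\Theta$. With \eqref{s}, this shows that $\sum_{\rm stray}\chi(z_j)\lesssim b_0^{-1/4}(\log b_0)\,\cE$.
\end{proof}

We also need a count at the microscopic scale. Let $J$ be the set of indices with $\dist(z_j)\le\lambda/2$ or $\dist(z_j)\ge2\lambda$. It contains every particle that is marginal for some grid. For $j\in J$, let $M_j$ be the number of particles within a distance $Cr_j$ of $z_j$. A disc of radius $O(r_j)$ about $z_j$ has $N\mu$-mass $O(1)$. So by \eqref{test}, it contains at most $C(1+\|E\|_{L^2(B)})$ particles, where $B$ is a concentric disc of radius $O(r_j)$. Square this bound and sum over the occupied boxes of a fixed lattice of mesh $r$, for each of the two values of $r$. There are at most $N$ such boxes, and so
\begin{equation}\label{M}
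\sum_{j\in J}M_j\lesssim\cE .
\end{equation}

\subsection{Localisation of the energy}

For a signed measure $u$ and a cell $A$, define the seminorm
\begin{equation}\label{bracket}
[u]_A=\sup\Big\{\Big|\int_A\psi\,du\Big|:\ \int_A|\nabla\psi|^2\le1,\ \int\psi\,d\omega_A=0\Big\}.
\end{equation}
It is conformally invariant, and $[\omega_A]_A=0$.

\begin{lemma}\label{local}
We have $\E\sum_AH_A\le H+C\eta^{1/4}\cE$.
\end{lemma}

\begin{proof}
Let $\nu_A$ be the sum of the smeared charges belonging to $A$, minus $n_A\omega_A$. Let $\kappa_A$ be the restriction to $A$ of the smeared marginal charges. On $A$ we have $\nu_A=\nu-\kappa_A+N\mu-n_A\omega_A$. Hence
\begin{equation}\label{three}
(2\pi)^{-1/2}\|\nu_A\|_A\le[\nu]_A+[\kappa_A]_A+[N\mu]_A .
\end{equation}
We estimate the three terms in turn.

\emph{The first term.} For the bulk cells, apply Lemma \ref{avg}(i) to $\xi E$. Here $\xi$ is a smooth cutoff with $0\le\xi\le1$, vanishing on $\{\dist\le\lambda\}$ and equal to $1$ on $\{\dist\ge2\lambda\}$. For the wall cells, apply Lemma \ref{avg}(ii) on each cylinder, to the gradient of $g*\nu$ in the coordinate $w$. That lemma involves the field only in $\{\dist<\lambda\}$, and the Dirichlet integral is conformally invariant. The two regions are disjoint. Since $T^{-1/2}=\eta^{1/4}$, adding the two bounds gives
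\begin{equation}\label{first}
2\pi\,\E\sum_A[\nu]_A^2\le(1+C\eta^{1/4})\,\|\nu\|^2 .
\end{equation}

\emph{The second term.} Work in the coordinate in which $A$ is a square of side $br$. Cover a strip of width $O(r)$ along $\partial A$ by squares $B\subset A$ of side comparable to $r$, with bounded overlap. Choose them so that the part in $A$ of each marginal disc lies in one of these squares, and assign the particle to that square. Let $k_B$ be the number of particles assigned to $B$.

A smeared charge has density $O((\eta r)^{-2})$. By H\"older's inequality and the embedding $H^1\subset L^8$, a particle assigned to $B$ satisfies
\[
\int_B|\psi|\,d\delta_{z_j}^{\eta r}\lesssim\eta^{-1/4}\Big(r^{-2}\int_B|\psi|^8\Big)^{1/8}\lesssim\eta^{-1/4}\Big(r^{-2}\int_B\psi^2+\int_B|\nabla\psi|^2\Big)^{1/2}.
\]
Let $\psi$ be as in \eqref{bracket}. By the Poincar\'e and trace inequalities, the integral of $\psi^2$ over the strip is $O(br^2)$. Summing over $B$ by Cauchy--Schwarz gives $[\kappa_A]_A^2\lesssim\eta^{-1/2}\,b\sum_Bk_B^2$. Therefore
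\[
\sum_A[\kappa_A]_A^2\lesssim\eta^{-1/2}\,b\sum_{j\ \rm marginal}M_j .
\]
Given $b$, a fixed disc meets the bulk grid, or a vertical side of a wall cell, with probability $O(\eta/b)$. It meets a horizontal side of a wall cell only when $b$ lies in an interval of length $O(\eta)$. Thus $\E\big(b\,1_{\{j\text{ marginal}\}}\big)\lesssim\eta$. By \eqref{M},
\begin{equation}\label{second}
\E\sum_A[\kappa_A]_A^2\lesssim\eta^{1/2}\cE .
\end{equation}

\emph{The third term.} On a bulk cell, $\rho$ differs from a constant by $O(\ell)$, so $[N\mu]_A\lesssim N\ell^3$. On a wall cell, the singular part of $\mu$ is a multiple of $\omega_A$, so $[N\mu]_A\lesssim N\ell^2$. It follows that $\sum_A[N\mu]_A^2$ is bounded as $N\to\infty$.

Combining these estimates in \eqref{three} by Minkowski's inequality, we get
\[
\E\sum_A\|\nu_A\|_A^2\le\|\nu\|^2+C\eta^{1/4}\cE .
\]
Now apply \eqref{smear} in each cell, with the same radii $\eta r_j$. Its last term is nonpositive, and the pair terms of the cells sum to at most $P$. Hence
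\[
2\sum_AH_A\le\sum_A\|\nu_A\|_A^2+P-L(N-s).
\]
By \eqref{s}, $Ls\le\eta^{1/4}\cE$ when $b_0$ is large. The lemma follows on comparing with the first inequality in \eqref{H}.
\end{proof}

\subsection{Summation over the cells}

\begin{proof}[Proof of Proposition \ref{upper}]
Write $H=(1-\theta)H+\theta H$. Use Lemma \ref{local} on the first part and \eqref{H} on the second. Since $\eta^{1/4}/\theta\to0$ as $\eta\to0$, for small $\eta$ we have
\[
H\ge(1-\theta)\,\E\sum_AH_A+\frac\theta4\,\cE-C\theta LN .
\]
By Lemma \ref{count}, we may take $b_0$ so large that $\Pi/\eta\le\beta\theta\cE/4$ for every grid. Put $\beta'=(1-\theta)\beta$. Jensen's inequality then gives the pointwise bound
\begin{equation}\label{point}
e^{-\beta H}\le e^{C\theta LN}\,\E\exp\Big(-\beta'\sum_AH_A-\frac\Pi\eta\Big).
\end{equation}

Since $\prod_jr_j=N^{-(N+N_w)/2}$, the definition of $H$ gives
\[
e^{-\beta F}\prod_jd^2z_j=N^{-(1-\beta/4)(N+N_w)}\,e^{-\beta H}\prod_j\frac{d^2z_j}{r_j^2}.
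\]
The last term of $\Pi/\eta$ absorbs the cost of replacing $N_w$ by $Nm$ in the exponent.

Insert \eqref{point} in \eqref{Y} and exchange the order of integration. For a fixed grid, the remaining integrand is a product over the cells and the stray particles. We drop the constraint on the total number of particles, and the factor $e^{-\beta N\zeta}\le1$ for particles in cells. This yields
\begin{equation}\label{prod}
e^{N\Lambda_N}\le e^{C\theta LN}\exp\Big(\int_\Sigma e^{-\chi/\eta-\beta N\zeta}\,\frac{d^2z}{r(z)^2}\Big)\;\E\prod_A\Xi_A,
\end{equation}
where
\[
\Xi_A=\sum_{n\ge0}e^{-(n-\bar n_A)^2/(\eta\bar n_A)}\,\frac1{n!}\int_{(A\cap\Sigma)^n}e^{-\beta'H_A}\prod_{j=1}^n\frac{d^2z_j}{r^2}.
\]
The integral in the exponent of \eqref{prod} is $O(Ne^{-1/\eta})$. On $\{\dist>\lambda\}$ this follows from (H3). On $\{\dist\le\lambda\}$ it follows from $\int_0^\infty N^2(1+Ny)^{-2}\,dy=N$.

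It remains to bound $\Xi_A$. By \eqref{fd}, there is a constant $C_\eta$ such that $\log K_{d,n}(\beta')\le n(f_d(\beta')+\eta)+C_\eta$ for all $n$. Put
\[
\phi_A=f_d(\beta')+\frac{\beta'-4}{2d}\log\varrho_A .
\]
By Lemma \ref{finite}, $|\phi_A|\le C$. Apply \eqref{cell} at the coupling $\beta'$. The powers of $r=N^{-1/d}$ cancel the power of $N$ there. So the logarithm of the $n$th term of $\Xi_A$ is at most
\[
C_\eta+n(\phi_A+2\eta)+Cn\Big|\log\frac n{\bar n_A}\Big|-\frac{(n-\bar n_A)^2}{\eta\bar n_A}.
\]
Use the inequality $u|\log u|\le|u-1|+(u-1)^2$ with $u=n/\bar n_A$, together with
\[
C|n-\bar n_A|\le\frac{(n-\bar n_A)^2}{4\eta\bar n_A}+C^2\eta\,\bar n_A .
\]
For small $\eta$, the logarithm of the $n$th term is then at most
\[
C_\eta+\bar n_A(\phi_A+C\eta)-\frac{(n-\bar n_A)^2}{2\eta\bar n_A}.
\]
Summing over $n$ costs a factor $O(\sqrt{\bar n_A})$. Since $\bar n_A\gtrsim b_0$, for $b_0$ large we conclude that $\log\Xi_A\le\bar n_A(\phi_A+C\eta)$.

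Finally, $N^{-1}\sum_A\bar n_A\phi_A$ is a Riemann sum, and it converges to $\Phi(\beta')$ uniformly over the grids. Thus \eqref{prod} gives
\[
\limsup_{N\to\infty}\Lambda_N\le\Phi\big((1-\theta)\beta\big)+C(\theta L+\eta).
\]
As $\eta\to0$ we have $\theta L\to0$, and $\Phi$ is continuous by Lemma \ref{finite}. This proves the proposition.
\end{proof}

Propositions \ref{lower} and \ref{upper} establish \eqref{Lambda}, and hence \eqref{main}. The values $f_1(2)$ and $f_2(2)$ are computed in \S\ref{S5.2}.

\section{Holes, confinement and the case $\beta=2$}\label{S5}

\subsection{Proofs of Corollary \ref{C1} and Proposition \ref{P1}}\label{S5.1}

Let $\mu_0=\rho1_{S_0}d^2z$ be the unconstrained equilibrium measure. Define $v=\frac12(Q-Q^U)$ in $U$ and $v=0$ elsewhere. With $\sigma$ as in \eqref{sigma}, put
\[
\mu=\rho1_{S_0\setminus U}\,d^2z+\sigma1_{\partial U}|dz| .
\]
Then $-\Delta v=2\pi(\mu-\mu_0)$. Since $v$ has compact support, $\mu$ has mass one and $g*\mu=g*\mu_0+v$.

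By Hopf's lemma, $\sigma>0$. The boundary values of $Q^U$ are real-analytic, so $Q^U$ extends harmonically across $\partial U$, and $\sigma$ is real-analytic. Outside $U$ the function $\zeta$ is the same for $\mu$ as for $\mu_0$. Thus (H1)--(H3) hold for $\Sigma=\C\setminus U$.

The signed measure $\mu-\mu_0$ is neutral and is carried by $S_0$, where $2g*\mu_0+Q$ is constant. Hence
\[
I_Q[\mu]-I_Q[\mu_0]=\|\mu-\mu_0\|^2=\frac1{8\pi}\int_U|\nabla(Q-Q^U)|^2 .
\]
Corollary \ref{C1} follows by subtracting the expansions \eqref{main} for $\C\setminus U$ and for $\C$.

For Proposition \ref{P1}(i), take $\Sigma=S=\{|z|\le t\}$ with $\rho=1/\pi$ and $\sigma=(1-t^2)/(2\pi t)$. Then $\zeta=0$ on $\Sigma$, $m=1-t^2$, and $I_Q[\mu]=t^2-t^4/4-\log t$. The unconstrained energy is $3/4$. Subtracting the two expansions gives the result.

For (ii), let $\Psi$ be the conformal map from the exterior of $\Omega$ onto the exterior of the unit disc, fixing $\infty$. Take $S=\emptyset$ and $\sigma=|\Psi'|/2\pi$. Then $m=1$, $\zeta=0$ on $\overline\Omega$, and $I_0[\mu]=-\log\kappa$. The function $\log|\Psi'|$ is harmonic outside $\Omega$ and equals $-\log\kappa$ at infinity. Therefore $\int\sigma\log\sigma\,|dz|=-\log(2\pi\kappa)$, and (ii) follows from \eqref{main}. \qed

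\subsection{The solvable coupling}\label{S5.2}

At $\beta=2$, a radially symmetric partition function is the product of the squared norms of the monomials $1,z,\dots,z^{N-1}$. For the unit disc with $Q=0$ this gives $Z_{N,2}=\pi^N/N!$. Comparison with Proposition \ref{P1}(ii) shows that $f_1(2)=1-\log2$.

For $Q=|z|^2$ on $\C$ it gives $Z_{N,2}=\prod_{j=0}^{N-1}\pi\,j!\,N^{-j-1}$. By Stirling's formula,
\[
\log Z_{N,2}=-\tfrac34N^2-\tfrac12N\log N+N\log\big(\pi\sqrt{2\pi}\big)+o(N).
\]
Since $\rho=1/\pi$, we get $f_2(2)=\frac12\log(2\pi^2)$. This completes the proof of Theorem \ref{T1}.

With both constants fixed, the theorem can be tested on a system that has a bulk and a wall. Take $Q=|z|^2$ and $U=\{|z|<t\}$ with $t<1$, so that $m=t^2$ and $\sigma=t/2\pi$. At $\beta=2$, Corollary \ref{C1} becomes
\[
\log\mathcal P_N(U)=-\frac{t^4}4N^2-\frac{t^2}2N\log N+t^2\Big(1-\log\big(t\sqrt{2\pi}\big)\Big)N+o(N).
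\]
These are the first three terms of the known expansion \cite{Fo92,Ch24}. Similarly, for two circular walls, \eqref{Phi} at $\beta=2$ reproduces the bulk and edge entropy terms of \cite{SF}, once their Jacobian factor is removed.

\appendix
\section{Appendix: Averaging estimates for vector fields}\label{App}

The seminorm $[\,\cdot\,]_A$ is that of \eqref{bracket}. In (i), $\omega_A$ is normalised area. In (ii), it is normalised length on the midline.

\begin{lemma}\label{avg}
Let $T\ge1$, and let $\ell$ have density $1/(T\ell)$ on $[\ell_0,e^T\ell_0]$. The following hold with an absolute constant $C$.

{\rm(i)} Let $E\in L^2(\C;\mathbb R^2)$ with $\dv E\in L^2$. Let $A$ run over a square grid of mesh $\ell$ with uniformly random orientation and position. Then
\[
\E\sum_A[\dv E]_A^2\le\Big(1+\frac CT\Big)\int_\C|E|^2 .
\]

{\rm(ii)} Let $\mathcal S$ be the strip $|y|\le e^T\ell_0$ in a cylinder of circumference $a\ge e^T\ell_0$. Let $E$ be a bounded field on $\mathcal S$, continuous off the axis $y=0$, whose divergence is a finite measure. Let $A$ run over $\lfloor a/\ell\rfloor$ consecutive squares of side $\ell$, with midlines on the axis and a uniformly random starting point. Then
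\[
\E\sum_A[\dv E]_A^2\le\Big(1+\frac C{\sqrt T}\Big)\int_{\mathcal S}|E|^2 .
\]
\end{lemma}

\begin{proof}
(i) Put $u=\dv E$ and $e_p(x)=e^{ip\cdot x}$. We have $[u]_A^2=\sum_k|\int_Au\psi_k|^2$, where $(\psi_k)$ is an orthonormal basis of the mean zero functions on $A$ for the Dirichlet inner product. Fix $\ell$ and the orientation, and use coordinates aligned with the grid. Averaging over the position, Plancherel's theorem and scaling give
\[
\E_{\rm position}\sum_A[u]_A^2=\frac1{(2\pi)^2}\int\frac{|\hat u(p)|^2}{|p|^2}\,\mathcal M(\ell p)\,dp,\qquad\mathcal M(p):=|p|^2[e_p]_\square^2 .
\]
By the Poincar\'e inequality, $\mathcal M(p)\le C|p|^2$. For large $p$, integrate by parts:
\[
i|p|^2\int_\square e_p\psi=\int_{\partial\square}e_p\,\psi\;p\cdot n-\int_\square e_p\;p\cdot\nabla\psi .
\]
The last integral is at most $|p|\,\|\nabla\psi\|_{L^2}$. The trace of $\psi$ on each side is bounded in $H^{1/2}$ by $C\|\nabla\psi\|_{L^2}$. For $\psi\in H^{1/2}(0,1)$, shifting the variable by half a period shows that
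\[
\Big|\int_0^1e^{iqx}\psi(x)\,dx\Big|\le C(1+|q|)^{-1/2}\|\psi\|_{H^{1/2}} .
\]
Hence $\mathcal M(p)\le1+C(1+|p_1|)^{-1/2}+C(1+|p_2|)^{-1/2}$.

Combining the two bounds, the average of $\mathcal M$ over the circle $|p|=s$ is at most $1+C\min(s^2,s^{-1/2})$. The function $\min(s^2,s^{-1/2})$ is integrable for $ds/s$. So the further average over $\ell$ is at most $1+C/T$, for every $p$. Since $|\hat u(p)|\le|p|\,|\hat E(p)|$, part (i) follows.

(ii) For almost every choice of the squares, $\dv E$ gives no mass to their boundaries. Let $\psi$ be as in \eqref{bracket}. Integration by parts gives
\[
\Big|\int_A\psi\,\dv E\Big|\le\|E\|_{L^2(A)}+\int_{\partial A}|\psi|\,|E| .
\]
By the Poincar\'e and trace inequalities, $\int_{\partial A}\psi^4\le C\ell$. Also $\int_{\partial A}|\ell/y|^{1/2}\le C\ell$. Two applications of the Cauchy--Schwarz inequality give
\[
\Big(\int_{\partial A}|\psi|\,|E|\Big)^2\le C\ell\int_{\partial A}|y/\ell|^{1/4}|E|^2 .
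\]
There are at most $2a/\ell$ vertical sides, and each is uniformly distributed around the cylinder. Summing over $A$ and averaging over the starting point, the right side contributes at most
\[
C\iint_{|y|\le\ell/2}|y/\ell|^{1/4}|E|^2\,dx\,dy+C\ell\sum_\pm\int|E(x,\pm\ell/2)|^2\,dx .
\]
Now average over $\ell$. The first term gives at most $CT^{-1}\int_{\mathcal S}|E|^2$, because $\int_{2|y|}^\infty|y/\ell|^{1/4}\,d\ell/\ell$ is a finite constant. The second term gives the same bound, because $\ell\cdot d\ell/(T\ell)=d\ell/T$. Finally, $\sum_A\|E\|_{L^2(A)}^2\le\int_{\mathcal S}|E|^2$, and Minkowski's inequality completes the proof.
\end{proof}

\end{document}
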